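\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Singular sets of full dimension for the Boussinesq system]{Singular sets of full dimension for the inviscid Boussinesq system with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Boussinesq system in the whole plane, with no viscosity, no diffusion and no external force. For every $D\in[0,2]$, we construct a smooth compactly supported temperature such that the fluid, released from rest, first becomes singular on a set of Hausdorff dimension $D$. For $D=2$, every $L^p$ norm of the vorticity with $p>1$ blows up, although the solution stays H\"older continuous with any exponent less than one. We also prove that the data with finite lifespan are dense among all smooth finite energy data, and we discuss the limit of vanishing diffusivity.
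\end{abstract}
\maketitle

\section*{Introduction}

This paper is concerned with the size of the singularities of the \emph{two-dimensional Boussinesq system}
$$
\begin{cases}
\pa_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta=0,\\
\pa_tu+u\cdot\nabla u-\nu\Delta u+\nabla\Pi=\theta\,e_2,\\
\dv u=0.
\end{cases}\leqno(B_{\kappa,\nu})
$$
Here $x\in\R^2$, $e_2=(0,1)$, and $\theta$, $u$, $\Pi$ are the temperature, the velocity and the pressure. We write $\omega=\pa_1u_2-\pa_2u_1$ for the vorticity. By a smooth solution we mean one with values in $H^\infty:=\bigcap_sH^s(\R^2)$. Such solutions exist for a short time and are unique \cite{CN}.

Smooth solutions are global as soon as $\kappa$ or $\nu$ is positive \cite{Chae,HL}. For $\kappa>0$ and $\nu=0$, R. Danchin and M. Paicu \cite{DP} extended Yudovich's theorem to $(B_{\kappa,0})$. They obtained a unique global solution whenever $\theta_0\in L^2\cap B^{-1}_{\infty,1}$, $u_0\in L^2$ and $\omega_0\in L^r\cap L^\infty$ for some $r\geq2$. Their proof rests on the inequality
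\begin{equation}\label{eq:vort}
\|\omega(t)\|_{L^p}\leq\|\omega_0\|_{L^p}+\int_0^t\|\pa_1\theta\|_{L^p}\,d\tau,
\end{equation}
whose right-hand side is controlled by the diffusion. They point to the case $\kappa=\nu=0$ as the main open problem; see also \cite{Moffatt}.

Much has been learnt about $(B_{0,0})$ since then. J. Chen and T. Hou \cite{CH} proved blow-up from smooth data in the presence of a boundary. In the plane, T. Elgindi and F. Pasqualotto \cite{EP} proved it for $C^{1,\alpha}$ data. The method of layers of D. C\'ordoba and L. Mart\'inez-Zoroa \cite{CM} led to blow-up with a force of limited regularity \cite{CLM}, and then with a smooth force in the work of L. Alp\"oge and T. Buckmaster \cite{AB}. In 2026 the force was removed for the three-dimensional Euler equations \cite{OA} (see also \cite{ABC,Z1}) and for the porous media equation \cite{Z2}. For the axisymmetric Euler equations and for $(B_{0,0})$, see \cite{Ax} and the preprint \cite{X} quoted there. We claim no priority for the mere existence of a smooth solution that blows up.

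As far as we know, these constructions follow a singularity at one point, or on one orbit of a symmetry. Two questions remain: how large can the singular set be, and how common are the data that blow up? For the Navier--Stokes equations the singular set is small \cite{CKN}. Mandelbrot conjectured that the singularities of fluid equations form fractal sets \cite[Chap.~11]{Man}. Our main result shows that for $(B_{0,0})$ every dimension occurs.

\begin{theorem}\label{th:main}
Let $D\in[0,2]$. There exist $\theta_0\in\cC_c^\infty(\R^2)$ and a nonempty compact set $\Sigma\subset\R^2$ of Hausdorff dimension $D$ such that the solution of $(B_{0,0})$ with data $(\theta_0,0)$ is smooth for $0\leq t<1$ and has the following properties.
\begin{enumerate}
\item[(i)] It extends continuously to $t=1$ and is bounded in $C^\gamma(\R^2)$ for all $\gamma<1$. Outside $\Sigma$, all its space derivatives extend continuously to $t=1$.
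\item[(ii)] Each point of $\Sigma$ is reached at time $1$ by a particle along which $\omega$ is unbounded.
\item[(iii)] If $D=2$, then $\int_0^1\|\omega\|_{L^p}\,dt=\infty$ for all $p\in\,]1,\infty]$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus no partial regularity theorem can bound the dimension of the singular set of $(B_{0,0})$ away from $2$, even at the first singular time and for almost Lipschitz solutions.
\end{remark}

\begin{remark}
We construct a sequence of exact solutions, each obtained from the previous one by adding fast oscillations, as in \cite{OA}. We take three ideas from that paper: keeping an \emph{upper} bound on the pressure Hessian, using it to solve the linearized equations as a two-point problem in time, and preserving it with a lopsided wave profile. The role of this bound in the least action principle goes back to Y. Brenier \cite{Br}. The need to cancel the vorticity of each new layer appears in \cite{CLM,AB}, where a force is available.

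Here the vorticity is cancelled by an explicit interaction of three waves. It requires no symmetry, so that it can be performed at very many points at once. We also solve the \emph{nonlinear} equations as a two-point problem, so that expansions of finite order suffice.
\end{remark}

Theorem \ref{th:main} is proved in the first section. In the second, we show that the data with finite lifespan are dense in $H^\infty$. The third section deals with the limit $\kappa\to0$ and lists some open questions. Two results on boundary value problems are proved in the appendix.

\section{Proof of Theorem \ref{th:main}}

We work in Lagrangian coordinates $a\in\R^2$. Dots denote time derivatives. We set $w^\perp=(-w_2,w_1)$, $(v\otimes w)z=(w\cdot z)v$ and
$$\{f,g\}=\pa_1f\,\pa_2g-\pa_2f\,\pa_1g=\curl(f\nabla g).$$
For a matrix, $\sH\leq K$ means that $z\cdot\sH z\leq K|z|^2$ for all $z$.

Fix $\Theta\in H^\infty$ and $\iota\in\{0,1\}$. We shall take $\iota=1$ for Theorem \ref{th:main} and $\iota=0$ in Section \ref{s:dense}. For $s\in\mathbb N$, let $Z^s=\dv(H^s)$, with norm $\||\nabla|^{-1}f\|_{H^s}$, and
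\begin{align*}
\cX^s&=\bigl\{\xi\in\cC^2([0,1];H^s(\R^2;\R^2)):\ \pa_t^\iota\xi(0)=0\bigr\},\\
\cY^s&=\bigl\{(f_1,f_2)\in\cC^2([0,1];Z^s)\times\cC([0,1];Z^s):\ \pa_t^\iota f_1(0)=0\bigr\}.
\end{align*}
The norm of $\cX^s$ is denoted by $\|\cdot\|_s$. To a map $X(t,a)$ with $X-a\in\bigcap_s\cX^s$ we associate $F=\nabla X$, $J=\det F$ and, when $J\neq0$,
$$\sH=(e_2\otimes\nabla\Theta-\ddot F)F^{-1}.$$
We call $X$ a \emph{flow} if
$$\cN(X):=\bigl(\{X_1,X_2\}-1,\ \{X_1,\ddot X_1\}+\{X_2,\ddot X_2-\Theta\}\bigr)=0.$$
Then $X(t)$ is an area preserving diffeomorphism, and $(\ddot X-\Theta e_2)\circ X^{-1}$ is curl free. Hence $\theta=\Theta\circ X^{-1}$ and $u=\dot X\circ X^{-1}$ form a smooth solution of $(B_{0,0})$, with $\sH=\nabla^2\Pi\circ X$ and $\nabla u\circ X=\dot FF^{-1}$.

The equation is quadratic: $\cN(X+\xi)=\cN(X)+\cL\xi+\cQ(\xi,\xi)$, where
\begin{align*}
\cL\xi&=\Bigl(\{X_1,\xi_2\}+\{\xi_1,X_2\},\ \sum_i\bigl(\{X_i,\ddot\xi_i\}+\{\xi_i,\ddot X_i-\delta_{i2}\Theta\}\bigr)\Bigr),\\
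\cQ(\xi,\zeta)&=\Bigl(\{\xi_1,\zeta_2\},\ \sum_i\{\xi_i,\ddot\zeta_i\}\Bigr).
\end{align*}
For $s\geq3$, the form $\cQ$ is bounded from $\cX^s\times\cX^s$ to $\cY^s$. We measure sizes by $\vartheta_s=\|\Theta\|_{H^{s+3}}$ and
$$|X|_s=2+\|X-a\|_s+\vartheta_s,\qquad [X]_s=2+\|F\|_{\cC^2(W^{s,\infty})}+\|\nabla\Theta\|_{W^{s,\infty}}.$$
No constant below depends on $\Theta$.

The next two statements are proved in the appendix. Their point is that the bounds are polynomial, whereas Gronwall's lemma would give exponential ones.

\begin{proposition}\label{p:inverse}
Let $X$ be a map with $|J-1|+|\dot J|\leq1/10$ and $\sH\leq1$.
\begin{enumerate}
\item[(a)] The operator $\cL$ has a right inverse $\cR$, which maps $\cY^s$ to $\cX^s$ with norm at most $[X]_s^{C_s}$ for every $s$.
\item[(b)] There is an absolute constant $C_0$ such that, if $\|\cN(X)\|_{\cY^3}\leq[X]_3^{-C_0}$, then there is a flow $Y$ with $\|Y-X\|_3\leq[X]_3^{C_0}\|\cN(X)\|_{\cY^3}$ and
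$$\|Y-a\|_s\leq(2+\|X-a\|_{s+3}+\vartheta_s)^{C_s}\quad\hbox{for all }s\geq3.$$
\end{enumerate}
\end{proposition}

\begin{lemma}\label{l:ode}
Let $\Lambda\geq2$ and $0\leq\varkappa\leq\Lambda$. Let $V$ be continuous with $-1\leq V\leq\Lambda$ on $[0,1]$, and $V\geq\varkappa^2$ on an interval $I$. Set $w(t)=\exp(-\varkappa|I\cap[t,1]|)$. For continuous $f$, the problem
$$\ddot y-Vy=f,\qquad\pa_t^\iota y(0)=0,\qquad y(1)=y_1$$
has a unique solution, and
$$|y|+|\dot y|+|\ddot y|\leq\Lambda^Cw(t)\bigl(|y_1|+\|f/w\|_{L^\infty}\bigr).$$
If $f=0$ and $y_1\neq0$, then $y\neq0$ and $\dot y/y\geq-2$ on $]0,1]$.
\end{lemma}

The proof of Theorem \ref{th:main} has six steps.
\begin{enumerate}
\item[1.] We compute the effect of a plane wave on one particle.
\item[2.] We insert such waves in an exact flow.
\item[3.] We show that three waves turn an unstable stratification at rest into a much stronger one, again at rest.
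\item[4.] We iterate.
\item[5.] We pass to the limit.
\item[6.] We measure the singular set.
\end{enumerate}

\subsubsection*{First step.}
A \emph{path} is a pair $(F,g)$, with $F\in\cC^2([0,1];SL_2(\R))$ and $g\in\R^2$, such that $\sH=(e_2\otimes g-\ddot F)F^{-1}$ is symmetric. If $\iota=1$ we also require $\dot F(0)=0$. Sizes and distances of paths are measured by $\|F\|_{\cC^2}+|g|$. In a flow, each label $a$ has a path $(\nabla X(\cdot,a),\nabla\Theta(a))$.

Consider a path with $\sH\leq1$. A \emph{wave} is a pair $(d,\beta)\in(\R^2\setminus\{0\})\times\R$. We set $v=Fd$, $n=v/|v|$ and $\gamma=g\cdot d$, so that $\ddot v+\sH v=\gamma e_2$. The amplitude $b$ of the wave is defined by
\begin{equation}\label{eq:b}
\frac d{dt}\bigl(|v|^2\dot b\bigr)=-\gamma v_2\,b,\qquad\pa_t^\iota b(0)=0,\qquad b(1)=\beta.
\end{equation}
For $y=|v|b$, this equation reads $\ddot y=Vy$ with
\begin{equation}\label{eq:V}
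V=\frac1{|v|}\frac{d^2|v|}{dt^2}-\frac{\gamma v_2}{|v|^2}=|\dot n|^2-n\cdot\sH n\geq-1.
\end{equation}
So $b$ is well defined by Lemma \ref{l:ode}. The wave produces the new path $(F^+,g)$, where
\begin{equation}\label{eq:new}
F^+=F(I+b\,d\otimes d^\perp)=(I+b\,v\otimes v^\perp)F.
\end{equation}
Its pressure Hessian is
\begin{equation}\label{eq:h}
\sH^+=\sH+h\,n^\perp\otimes n^\perp,\qquad h=-\gamma bv_1-2\dot b\det(v,\dot v).
\end{equation}
Indeed, since $(F^+)^Tv^\perp=d^\perp$, the identity $\ddot F^++\sH^+F^+=e_2\otimes g$ reduces to
$$\ddot b\,v+2\dot b\,\dot v+\gamma b\,e_2+h|v|^{-2}v^\perp=0.$$
The components of this equation along $v$ and $v^\perp$ are \eqref{eq:b} and the definition of $h$. Such waves on affine flows are classical \cite{CC}.

The waves $(d,\beta)$ and $(d/|d|,|d|^2\beta)$ have the same effect. Applying Lemma \ref{l:ode} to $y$, and to the difference of two such solutions, gives the following fact.
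\begin{enumerate}
\item[(P)] If $|d|=1$, and $\Lambda\geq2$ bounds $|\beta|$ and the sizes of the paths, then $V$, $h$ (in $\cC^0$) and $b$, $F^+$ (in $\cC^2$) are bounded by $\Lambda^C$. They are $\Lambda^C$-Lipschitz functions of $\beta$ and of the path, among paths with $\sH\leq1$. The constant $C$ is absolute.
\end{enumerate}

\subsubsection*{Second step.}
We now realize many waves at once in an exact flow.

\begin{proposition}\label{p:insert}
There are an absolute constant $C_1\geq2$ and, for each $k\geq3$, integers $S_k\geq4$ (increasing with $k$) and $m_k\geq k+2C_1+4$, with the following property. Let $X$ be a flow with $|X|_{S_k}\leq\Lambda$ and $\sH\leq K$. Let $\delta,\eta\in[1/\Lambda,1/10]$ with $K+3\eta\leq1$, and set
$$\ell=\Lambda^{-C_1},\qquad\lambda=\Lambda^{m_k}.$$
Consider disjoint closed balls $B(c,\ell)\subset B(0,1)$. For each of them, let $(d,\beta)$ be a wave on the path of $c$, with $|d|=1$, $|\beta|\leq\Lambda$ and
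\begin{equation}\label{eq:hyp}
-\eta/\delta\leq h\leq\eta\ \hbox{ on }[0,1],\qquad V\geq2\varkappa^2\ \hbox{ on }I.
\end{equation}
Here $\varkappa\geq1$ and the interval $I\subset[t_*,1]$ may depend on the ball, and $\varkappa|I|\geq\Gamma$. Call \emph{core} of the ball the set
$$\bigl\{a:\ |a-c|\leq\ell/2,\ \ \mathrm{dist}\bigl(\lambda d^\perp\cdot(a-c),2\pi\Z\bigr)\leq\delta\bigr\}.$$
Then there is a flow $Y$ such that:
\begin{enumerate}
\item[(a)] its pressure Hessian is $\leq K+3\eta$;
\item[(b)] the path of each point of a core is within $1/\Lambda$ of the path produced by the wave $(d,\beta)$ at the center $c$;
\item[(c)] $Y-X=\bar\xi+\xi^*$, where $\|\bar\xi\|_k\leq\lambda^{-1/2}$, $\xi^*$ is supported in the balls, and $\|\xi^*\|_{\cC^2([0,t_*];H^k)}\leq\lambda^ke^{-\Gamma}$;
\item[(d)] $\|Y-X\|_{\cC^2(W^{i,\infty})}\leq\lambda^{i-1+1/k}$ for $i=0,1$;
\item[(e)] $|Y|_s\leq(\lambda+\vartheta_s)^{C_{k,s}}$ for all $s$.
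\end{enumerate}
\end{proposition}

\begin{proof}
We use an expansion of order $N$, where $N$ depends only on $k$ and is fixed at the end. Only finitely many norms occur in this expansion. We take $S_k$ large enough to control them, and then $m_k$ so large that each factor $\Lambda^C$ below is at most $\lambda^{1/(2k)}$.

By (P) we can choose the absolute constant $C_1$ with the following property. On each ball, the quantities $h$, $V$, $F^+$, $g$ attached to the wave $(d,\beta)$ and to the label $a$ differ from their values at $c$ by at most $1/(4\Lambda)$. In particular $V\geq\varkappa^2$ on $I$ throughout the ball. Let $w$ be the weight of Lemma \ref{l:ode} for that ball.

\smallbreak\noindent\emph{Profiles.}
We consider functions $\xi(t,a,\sigma)$ that are $2\pi$-periodic in $\sigma$. We split them as $\bar\xi+\xi^*$, where $\bar\xi=\langle\xi\rangle$ is the mean in $\sigma$. The part $\xi^*$ is always supported inside the balls, where it is evaluated at $\sigma=\lambda d^\perp\cdot(a-c)$. We say that $\xi$ is \emph{controlled} if $\pa_t^\iota\xi(0)=0$ and
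$$\|\bar\xi\|_s\leq\Lambda^C,\qquad|\pa_t^i\pa_{a,\sigma}^\alpha\xi^*|\leq\Lambda^Cw(t)\quad(i\leq2),$$
for all the orders $s$, $\alpha$ that are needed. Controlled sources $(f_1,f_2)$ are defined likewise, with $\cY^s$ for the mean and no time derivative on $f_2$.

After evaluation, $\{f,g\}$ becomes $\{f,g\}+\lambda[f,g]$, where
$$[f,g]=\pa_df\,\pa_\sigma g-\pa_\sigma f\,\pa_dg,\qquad\pa_d=d\cdot\nabla_a.$$
Accordingly $\cL$ and $\cQ$ become $\cL+\lambda\cL'$ and $\cQ+\lambda\cQ'$. Since $\pa_dX=v$ and $\pa_d(\ddot X-\Theta e_2)=-\sH v$, we have
$$\cL'\xi=\pa_\sigma\bigl(v^\perp\cdot\xi,\ v\cdot(\ddot\xi+\sH\xi)\bigr).$$

For each controlled source $f$ with zero mean, $\cL'\xi^*=f$ has a controlled solution. To see this, let $(\phi_1,\phi_2)$ be the primitive of $f$ in $\sigma$ with zero mean, and put $\xi^*=yn+\phi_1v^\perp/|v|^2$. The equation becomes
$$\ddot y-Vy=\phi_2/|v|-n\cdot(\pa_t^2+\sH)\bigl(\phi_1v^\perp/|v|^2\bigr).$$
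We solve it by Lemma \ref{l:ode} with $y(1)=0$. The same lemma bounds the derivatives in $(a,\sigma)$, and supports are preserved.

\smallbreak\noindent\emph{The expansion.}
Let $\varphi$ be $2\pi$-periodic with zero mean, such that
$$\varphi'=1\ \hbox{ on }[-\delta,\delta],\qquad-\delta\leq\varphi'\leq1,\qquad\|\varphi\|_{C^s}\leq C_s\delta^{-s}.$$
One gets $\varphi'$ by subtracting its mean from a bump supported in $[-2\delta,2\delta]$ and normalizing. Let $0\leq\chi\leq1$ be a cut-off at scale $\ell$, supported inside the balls and equal to $1$ on each $B(c,\ell/2)$. We look for $\xi=\sum_{j=1}^N\lambda^{-j}\xi_j$ with
$$\xi_1^*=\varphi(\sigma)\chi(a)\,b(t,a)\,v(t,a).$$
This profile is controlled, and $\cL'\xi_1^*=0$ by \eqref{eq:b}. For $j\geq1$, the coefficient of $\lambda^{-j}$ in $\cN(X+\xi)$ is
$$\cL'\xi_{j+1}^*+\cL\xi_j+\sum_{i+l=j}\cQ(\xi_i,\xi_l)+\sum_{i+l=j+1}\cQ'(\xi_i,\xi_l).$$

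Suppose that $\xi_1,\dots,\xi_{j-1}$ and $\xi_j^*$ are known and controlled. We have
$$\langle[f,g]\rangle=\pa_d\langle f^*\pa_\sigma g^*\rangle,\qquad\langle\{f,g\}\rangle=\curl\langle f\nabla g\rangle.$$
So the mean of the two sums is already known, and is a controlled source. We cancel it by choosing $\bar\xi_j$ with Proposition \ref{p:inverse}(a). Next, each term in the oscillating part of $\cL\xi_j$ and of the two sums contains a factor $\xi_i^*$. Since $w\leq1$, this part is controlled, and we cancel it by choosing $\xi_{j+1}^*$. In this way all the coefficients with $j<N$ vanish.

Let $X^\flat=X+\xi$, after evaluation. The mean part of the remainder $\cN(X^\flat)$ is at most $\Lambda^C\lambda^{-N}$ in $\cY^3$. The oscillating part belongs to $\cY^3$ by difference, and is supported in $B(0,1)$. It therefore has zero integral, and its $Z^3$ norm is bounded by its $H^2$ norm. Hence
$$\|\cN(X^\flat)\|_{\cY^3}\leq\Lambda^C\lambda^{2-N},\qquad\|X^\flat-a\|_r\leq\lambda^r\quad(1\leq r\leq N+2k).$$

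Let $\mu=\varphi'(\sigma)\chi(a)\in[-\delta,1]$. In $\cC^2(L^\infty)$ we have
\begin{equation}\label{eq:lead}
\nabla X^\flat=F+\mu b\,v\otimes d^\perp+O(\Lambda^C/\lambda).
\end{equation}
The main term is the path produced by the wave $(d,\mu\beta)$. By \eqref{eq:h}, the matrix $\sH$ of $X^\flat$ is thus $\sH+\mu h\,n^\perp\otimes n^\perp+O(\Lambda^C/\lambda)$. By \eqref{eq:hyp} and the choice of $C_1$, we have $\mu h\leq2\eta$.

\smallbreak\noindent\emph{The correction.}
Let $\widetilde X-a$ be the Fourier truncation of $X^\flat-a$ to frequencies at most $\lambda^2$. Taking $r=N+2k$ above, we get
$$\|\widetilde X-X^\flat\|_k\leq\lambda^{-N},\qquad\|\cN(\widetilde X)\|_{\cY^3}\leq\lambda^{4-N},\qquad\|\widetilde X-a\|_s\leq\lambda^{3s+1}\ \hbox{ for all }s.$$
For large $N$, the map $\widetilde X$ satisfies the hypotheses of Proposition \ref{p:inverse}, and $[\widetilde X]_3\leq\lambda^{21}$. We obtain a flow $Y$ satisfying (e), with
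$$\|Y-\widetilde X\|_3\leq\lambda^{21C_0+4-N},\qquad\|Y-\widetilde X\|_{2k}\leq\lambda^{C_k'},$$
where $C_k'$ does not depend on $N$. By interpolation, we can fix $N$ so that $\|Y-X^\flat\|_k\leq\lambda^{-2}$.

Now (a) and (b) follow from \eqref{eq:lead}, since $\mu=1$ on the cores. Properties (c) and (d) follow from the bounds on the profiles, since $w\leq e^{-\Gamma}$ on $[0,t_*]$.
\end{proof}

\subsubsection*{Third step.}
Given a path and $G>0$, we rescale it by
$$E(\tau)=F(1+\tau/\sqrt G)\,F(1)^{-1},\qquad\hat g=G^{-1}F(1)^{-T}g.$$
We say that the path is \emph{$L$-quiet} if, for some $G\geq L^4$,
\begin{equation}\label{eq:quiet}
\|E-I\|_{\cC^2([-L,0])}+|\hat g+e_2|\leq1/L.
\end{equation}
This means that the particle sees a fluid almost at rest and hot below, during $L$ growth times of the Rayleigh--Taylor instability. The \emph{vorticity} of a path is $U_{21}-U_{12}$, where $U=\dot FF^{-1}$.

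\begin{proposition}\label{p:three}
There are absolute constants $L_*$ and $C_2$ with the following property. Let $(F,g)$ be an $L$-quiet path of size at most $M$, with $\sH\leq3/4$, and let
$$L_*\leq L\leq M\leq L_+\leq\exp(L^{2/3}).$$
Set $A_1=A_2=1$ and $A_3=A=L_+^{10}$. There are three successive waves, with unit directions, producing paths $F_1,F_2,F_3$ such that:
\begin{enumerate}
\item[(a)] $|\beta_j|\leq M^{C_2}A_j$ and $-M^{C_2}A_j\leq h_j\leq1/L_+$ on $[0,1]$;
\item[(b)] $V_j\geq3\varkappa^2$ on an interval $I\subset[1-1/L,1]$, where $\varkappa\geq1$ and $\varkappa|I|\geq L^{3/4}/12$;
\item[(c)] every path within $L_+^{-C_2}$ of $(F_3,g)$ is $L_+$-quiet, and its vorticity exceeds $A$ in modulus on a subinterval of $[0,1-1/M]$ of length at least $1/M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Formulae \eqref{eq:b}--\eqref{eq:h} keep their form when $(t,F,g,d)$ is replaced by $(\tau,E,\hat g,F(1)d)$, and $\sH$, $V$, $h$ are divided by $G$. We work in these variables and write primes for $\tau$-derivatives.

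Let $\e=L^{-1/4}$. For a parameter $r\in[2,4]$, we take
\begin{align*}
d_1&=(1,1),&b_1(0)&=-\frac{\e(r-1)}{1+r+\e(r-1)},\\
d_2&=(1,-\e),&b_2(0)&=\frac r{2\e},\\
d_3&=(1,\e),&b_3(0)&=-A.
\end{align*}
The third wave creates the new stratification. The first makes it horizontal at $\tau=0$, and the second brings it to rest. The rescaled paths are denoted by $E_1,E_2,E_3$. The symbols $O$ and $o$ refer to $L\to\infty$ and are uniform in all other data.

\smallbreak\noindent\emph{Two general facts.}
For each wave, $\rho=y'/y$ and $R=|v|^2b'/b=|v|^2\rho-v\cdot v'$ satisfy
\begin{equation}\label{eq:ric}
\rho'=V-\rho^2,\qquad R'=-\gamma v_2-\frac{R^2}{|v|^2},\qquad h=-b\Bigl(\gamma v_1+\frac{2R\det(v,v')}{|v|^2}\Bigr).
\end{equation}
Let $\mu\in\{\e,1\}$ and $-L/4\leq\tau_1\leq0$. Suppose that on $[-L,\tau_1]$, for some function $\rho_0$,
\begin{equation}\label{eq:comp}
\mu^2/3\leq V\leq2\mu^2,\qquad V=\rho_0'+\rho_0^2+o(\mu^2),\qquad\mu/2\leq\rho_0\leq\mu.
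\end{equation}

The first fact is that $\rho=\rho_0+o(\mu)$ on $[-L/2,\tau_1]$. Indeed, Lemma \ref{l:ode} gives $\rho(-L)\geq-2G^{-1/2}\geq-2\e^8$. By comparison,
$$\tfrac\mu2\tanh\bigl(\tfrac\mu2(\tau+L-1)\bigr)\leq\rho\leq2\mu\coth\bigl(2\mu(\tau+L)\bigr).$$
So $0\leq\rho\leq C\mu$ for $\tau\geq-3L/4$. It remains to integrate
$$(\rho-\rho_0)'+(\rho+\rho_0)(\rho-\rho_0)=o(\mu^2).$$

The second fact is that \eqref{eq:comp} implies (b). We take $\varkappa=\e\sqrt G/3$, and for $I$ the interval corresponding to $[-L/2,-L/4]$. Lemma \ref{l:ode} then shows that $b$, $b'$, $b''$ and $h$ are $O(L_+^C\exp(-L^{3/4}/12))$ for $\tau\leq-L/2$, back to $t=0$. This is smaller than any fixed power of $1/L_+$, and we call such terms negligible. So the upper bound in (a) follows if $h\leq0$ on $[-L/2,0]$. That bound also keeps $\sH\leq1$ for the next wave.

\smallbreak\noindent\emph{The first wave.}
By \eqref{eq:quiet}, $v=d_1+O(\e^4)$ in $\cC^2$ and $\gamma=-1+O(\e^4)$. Thus $V=1/2+O(\e^4)$ by \eqref{eq:V}, and \eqref{eq:comp} holds with $\mu=1$, $\tau_1=0$ and $\rho_0=2^{-1/2}$. On $[-L/2,0]$ we get $b_1<0$ and $b_1'/b_1=2^{-1/2}+o(1)$, so $h_1<0$ by \eqref{eq:ric}.

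It follows that $E_1-I$ and its first two derivatives are $O(\e^4+\e e^{\tau/2})$ on $[-L,0]$. Let $\tau_0=-\e^{-1/2}$. These quantities are then $O(\e^4)$ on $[-L,\tau_0]$ and $O(\e)$ on $[\tau_0,0]$.

\smallbreak\noindent\emph{The second wave.}
Here $v=E_1d_2$ and $\gamma=\e+O(\e^4)$. On $[-L,\tau_0]$ we have $V=\e^2+O(\e^4)$, so \eqref{eq:comp} holds with $\mu=\rho_0=\e$ and $\tau_1=\tau_0$. Hence $R=\e+o(\e)$ on $[-L/2,\tau_0]$.

On $[\tau_0,0]$ we have $\gamma v_2=O(\e^2)$, so by \eqref{eq:ric} $R$ changes only by $O(\e^{3/2})$ there. On $[-L/2,0]$ we therefore have $b_2>0$ and $h_2=-b_2(\e+O(\e^2))<0$.

Set $q=2\e b_2$. Then $0<q\leq4$ on $[-L,0]$. Using \eqref{eq:b} for $q''$, we get
\begin{equation}\label{eq:q}
\begin{aligned}
&q'=\e q+o(\e),&&q''=\e^2q+o(\e^2)&&\hbox{on }[-L,\tau_0],\\
&q=r+o(1),&&q'=O(\e),\quad q''=O(\e^2)&&\hbox{on }[\tau_0,0].
\end{aligned}
\end{equation}
Moreover $q'/q=\e+o(\e)$ on $[-L/2,0]$.

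\smallbreak\noindent\emph{The third wave.}
Since $d_2^\perp\cdot d_3=2\e$, we have
$$v=E_2d_3=E_1\bigl(1+q,\ \e(1-q)\bigr),\qquad\gamma=-\e+O(\e^4).$$
As $E(0)=I$, our choice of $b_1(0)$ gives exactly
\begin{equation}\label{eq:flat}
v_2(0)=0.
\end{equation}
On $[-L,\tau_0]$, \eqref{eq:V} and \eqref{eq:q} give
$$V=\e^2\Bigl(\frac q{1+q}+\frac{1-q}{(1+q)^2}+o(1)\Bigr)=\e^2\Bigl(\frac{1+q^2}{(1+q)^2}+o(1)\Bigr).$$
The limiting Riccati equation has an explicit solution:
$$\varrho(q)=1-\frac{2q}{(q+1)(q+3)}\in\Bigl[\frac12,1\Bigr],\qquad q\frac{d\varrho}{dq}+\varrho^2=\frac{1+q^2}{(1+q)^2}.$$
So \eqref{eq:comp} holds with $\mu=\e$, $\tau_1=\tau_0$ and $\rho_0=\e\varrho(q)$. Therefore
\begin{equation}\label{eq:R}
R=\e\bigl((1+q)^2\varrho(q)-(1+q)q+o(1)\bigr)=\e\Bigl(\frac{(1+q)(3-q)}{3+q}+o(1)\Bigr)
\end{equation}
on $[-L/2,\tau_0]$. This extends to $[\tau_0,0]$, where $R$ changes by $O(\e^{3/2})$ as before.

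On $[-L/2,0]$ we have $b_3<0$, $\gamma v_1=-\e(1+q+o(1))$ and $R\det(v,v')=O(\e^2)$. Hence $h_3<0$ there. This proves (b) and the upper bound in (a). The other bounds in (a) follow from (P) and from the linearity of $h$ in $\beta$.

By \eqref{eq:R}, $R(0)$ is positive for $r=2$ and negative for $r=4$. It depends continuously on $r$. We fix $r$ so that
\begin{equation}\label{eq:rest}
b_3'(0)=0.
\end{equation}

\smallbreak\noindent\emph{The new quiet interval.}
By \eqref{eq:new}, a wave adds $b'\,v\otimes v^\perp$ to $U=E'E^{-1}$, and $-\gamma b\,v^\perp$ to $E^{-T}\hat g$. Hence $U_2$, $U_2'$ and $E_2^{-T}\hat g$ are $O(1)$ on $[-L/2,0]$, where $U_j=E_j'E_j^{-1}$. By \eqref{eq:flat},
$$E_3(0)^{-T}\hat g=-We_2+O(1),\qquad W:=|\gamma|A\,v_1(0)\approx\e A,\qquad W\geq L_+^9.$$
On $[-1,0]$, \eqref{eq:flat} and \eqref{eq:b} give $(|v|^2b_3')'=O(W|\tau|)$. With \eqref{eq:rest}, this yields
$$U_3=O(1+W\tau^2),\qquad U_3'=O(1+W|\tau|).$$
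We now rescale $F_3$ with $G_+=GW\geq L_+^4$, that is, we use the time $\sqrt W\tau$. On $[-L_+,0]$ the new velocity gradient is $O(L_+^2W^{-1/2})$, and its derivative is $O(L_+W^{-1/2})$. So the left-hand side of \eqref{eq:quiet}, with $L_+$ in place of $L$, is $O(L_+^3W^{-1/2})=O(L_+^{-3/2})$.

Finally, for $-2/\e\leq\tau\leq-1/\e$ we have $q\leq1.6$. There $R\geq\e/2$ and $|b_3|\geq cA$. The third wave contributes $-Rb_3$ to the rescaled vorticity. So the vorticity of $F_3$ is at least $\sqrt G(c\e A-C)\geq2A$ in modulus. Since $G\leq2M^2$, this time interval is as required in (c).

Both conclusions have room to spare, and all sizes are at most $L_+^C$. They therefore persist for paths within $L_+^{-C_2}$ of $(F_3,g)$, if $C_2$ is large.
\end{proof}

\subsubsection*{Fourth step.}
We construct flows $X_0,X_1,\dots$ by repeated use of Proposition \ref{p:insert}. From now on, subscripts on $X$ number these flows. The balls used to pass from $X_{j-1}$ to $X_j$ form the \emph{generation} $j$, and their parameters are $\Lambda_j,\ell_j,\delta_j,\lambda_j$. Let $\bar D=D$ if $D>0$, and $\bar D=2$ if $D=0$. We shall ensure that
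\begin{equation}\label{eq:sep}
\Lambda_{j+1}\geq\lambda_j^{4/\bar D}.
\end{equation}

The first generation is the single ball $B(0,\ell_1)$. If $D=0$, every generation is the single ball $B(0,\ell_j)$. If $D>0$, generation $j+1$ consists of all the balls of radius $\ell_{j+1}$ that lie in a core of generation $j$ and are centered on the lattice
$$\rho_{j+1}\Z^2,\qquad\rho_{j+1}=3\ell_{j+1}^{D/2}.$$
These balls are disjoint. By \eqref{eq:sep}, $\rho_{j+1}\leq3\lambda_j^{-2}$, which is much smaller than the width $2\delta_j/\lambda_j$ of the strips that form a core. In all cases, each ball of generation $j+1$ lies in a core of generation $j$.

Generations are grouped by three into \emph{stages}. At the beginning of a stage we have a flow $X$, an integer $k\geq3$ and numbers $L$, $M$ satisfying the following condition.
\begin{enumerate}
\item[(S)] We have $L(k,D)\leq L\leq M\leq e^{\sqrt L}$ and $\sH\leq3/4-10/M$. The number $M$ bounds $|X|_{S_k}$ and the sizes of all paths. All points of the cores of the last generation have $L$-quiet paths (at the first stage, this is required only of the label $0$).
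\end{enumerate}
The threshold $L(k,D)$ is taken large enough for what follows.

Set $L_+=M^k$. At the center of each ball of the first generation of the stage, Proposition \ref{p:three} provides three waves. We use the first in that ball, the second in its children, and the third in its grandchildren. The three applications of Proposition \ref{p:insert} are made with
$$\eta=1/M,\qquad\delta=M^{-C_2-2}/A_i\ \ (i=1,2,3),\qquad t_*=1-1/L,\qquad\Gamma=L^{3/4}/12.$$
For the first one we take $\Lambda=L_+^{C_3}$, where $C_3$ is a large absolute constant. After an application with frequency $\lambda$, the next value of $\Lambda$ is $\lambda^p$. After the third application, we call this number $M_+$ instead.

By Proposition \ref{p:insert}(e), we can choose $p=p(k,D)\geq4/\bar D$ so that $\lambda^p$ bounds $|\cdot|_{S_k}$ and the sizes of all paths of the new flow. We can also ensure that it bounds $|\cdot|_{S_{k+1}}$ whenever $\vartheta_{S_{k+1}}\leq M$. This choice gives \eqref{eq:sep}, within a stage and between stages.

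By (P) and Proposition \ref{p:insert}(b), the paths in the successive cores are within $L_+^{C-C_3}$ of the paths $F_1,F_2,F_3$ designed at their ancestor. The same is true of the corresponding $h$ and $V$. For large $C_3$, hypothesis \eqref{eq:hyp} therefore holds at each application, and Proposition \ref{p:three}(c) applies at every point of the last cores. The upper bound on $\sH$ has increased by at most $9/M$.

The three frequencies and $M_+$ are powers of $M$, with exponents depending only on $(k,D)$. Since $M\leq e^{\sqrt L}$, we have
\begin{equation}\label{eq:gain}
\lambda^ke^{-\Gamma}\leq\lambda^{-1/2},\qquad10M\leq L_+\leq M_+\leq\exp(L_+^{1/4}).
\end{equation}
The first inequality is the key point: the amplification beats every power of the frequency that we need. With Proposition \ref{p:insert}(c), it shows that the flow $X_+$ obtained at the end of the stage satisfies
\begin{equation}\label{eq:small}
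\|X_+-X\|_{\cC^2([0,1-1/L];H^k)}\leq1/M.
\end{equation}

Condition (S) holds for $(X_+,k,L_+,M_+)$. It also holds with $k+1$ in place of $k$ as soon as $M\geq L(k+1,D)+\vartheta_{S_{k+1}}$, and in that case we increase $k$. Since $\Theta$ is fixed and $M\to\infty$, the integer $k$ tends to infinity. In particular $\Lambda_j=\lambda_j^{o(1)}$.

It remains to find a starting flow. Let $0\leq\psi\leq1$ be an even function in $\cC_c^\infty(\R)$, equal to $1$ near $0$, and let $\varsigma=L^{-4}/8$. The function
$$2L^4\bigl(\varsigma\psi(z)-\psi(z/\varsigma)\bigr)$$
is even and has zero mean, so it is $P''$ for some $P\in\cC_c^\infty(\R)$. We have $P''\leq1/4$ and $G:=-P''(0)\geq L^4$. Take $\iota=1$ and
$$\Theta(a)=\psi(\alpha a_1)P'(a_2),$$
with $\alpha$ small. For the identity map $X=a$ we have $J=1$, $\sH=e_2\otimes\nabla\Theta\leq1/4+\alpha L^C$ and $[X]_3\leq L^C$. Moreover
$$\cN(X)=(0,\pa_1\Theta),\qquad\pa_1\Theta=\pa_2\bigl(\alpha\psi'(\alpha a_1)P(a_2)\bigr),$$
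so that $\|\cN(X)\|_{\cY^3}\leq\alpha^{1/2}L^C$.

Let $\alpha$ be a large negative power of $L$. Proposition \ref{p:inverse}(b) gives a flow $X_0$ with $\|X_0-a\|_3\leq L^{-10}$ and $|X_0|_{S_3}\leq L^C$. For large $L$, it satisfies $\sH\leq1/2$ and its path at $0$ is $L$-quiet. So (S) holds with $k=3$ and $M=e^{\sqrt L}$.

\subsubsection*{Fifth step.}
By \eqref{eq:small}, the flows converge in $\cC^2([0,T];H^s)$ for all $T<1$ and all $s$. The limit $X$ solves $\cN(X)=0$ on $[0,1[$, and gives a smooth solution of $(B_{0,0})$. Since $\dot X(0)=0$, its data are
$$u_0=0,\qquad\theta_0=\Theta\circ X(0)^{-1}\in\cC_c^\infty(\R^2).$$

By Proposition \ref{p:insert}(d) and interpolation, $X_j-a$ also converges in $\cC^2([0,1];C^\gamma)$ for every $\gamma<1$. Moreover
$$\|\nabla X_j\|_{L^\infty}\leq\lambda_j^{o(1)},\qquad\|X-X_j\|_{L^\infty}\leq\lambda_{j+1}^{-1+o(1)}.$$
As $X_j(t)$ preserves area, its inverse has the same Lipschitz bound. For large $j$ and $r=|a-a'|\geq\lambda_{j+1}^{-1/2}$, we get
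$$|X(t,a)-X(t,a')|\geq r\lambda_j^{-o(1)}-\lambda_{j+1}^{-1+o(1)}\geq r\lambda_j^{-o(1)}.$$
For small $r$, choosing $j$ with $\lambda_{j+1}^{-1/2}\leq r<\lambda_j^{-1/2}$ gives the lower bound $r^{1+o(1)}$. So $X(t)$ is a homeomorphism for all $t\leq1$. Both $X(t)-a$ and $X(t)^{-1}-x$ are bounded in $C^\gamma$ for all $\gamma<1$, uniformly in $t$. This proves the first assertion of (i).

Let $\mathcal K$ be the nonempty compact set of labels that belong to a ball of every generation, and set $\Sigma=X(1,\mathcal K)$. A small neighborhood of a label $a\notin\mathcal K$ meets only finitely many generations. By Proposition \ref{p:insert}(c), $X$ is $\cC^2$ in time and smooth in space on that neighborhood up to $t=1$, with Jacobian $1$. This completes the proof of (i).

Consider a stage, and a label in one of its last cores. In the flow $X_+$, its vorticity exceeds $A=M^{10k}$ in modulus on a subinterval of $[0,1-1/M]$ of length at least $1/M$. By \eqref{eq:small}, all the later stages change its path by $O(1/M_+)$ on that interval. This path has size at most $M_+$, and the vorticity is a quadratic form in $(F,\dot F)$. So the vorticity changes by $O(1)$, and in the limit
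\begin{equation}\label{eq:big}
|\omega(t,X(t,a))|\geq A/2\quad\hbox{on a time interval of length at least }1/M.
\end{equation}
A label in $\mathcal K$ lies in a last core of every stage. This proves (ii).

\subsubsection*{Sixth step.}
The H\"older bounds on $X(1)$ and its inverse show that $\Sigma$ and $\mathcal K$ have the same Hausdorff dimension. If $D=0$, then $\mathcal K$ is a point. Let $D>0$. Generation $j$ has at most $C\ell_j^{-D}$ balls, so $\dim\mathcal K\leq D$.

A ball of generation $j$ has at least $c\,\delta_j\ell_j^2/\rho_{j+1}^2$ children. At most $C\delta_jr^2/\rho_{j+1}^2$ of them meet a given disc of radius $r\geq1/\lambda_j$. Let $\mathfrak m$ be the probability measure on $\mathcal K$ obtained by sharing the mass of each ball equally among its children. A ball of generation $j+1$ has mass at most
$$C\rho_{j+1}^2/(\delta_j\ell_j^2)\leq\rho_{j+1}^2\Lambda_j^C,$$
with $C$ absolute. Recall that $\rho_{j+1}^2=9\ell_{j+1}^D$. Let $B_r$ be a disc of small radius $r$.

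If $\ell_{j+1}\leq r\leq1/\lambda_j$, then $B_r$ meets at most $C(1+r^2/\rho_{j+1}^2)$ balls of generation $j+1$. Hence
$$\mathfrak m(B_r)\leq C(\rho_{j+1}^2+r^2)\Lambda_j^C\leq r^{D-o(1)}.$$
If $1/\lambda_j\leq r\leq\ell_j$, then $B_r$ meets a bounded number of balls of generation $j$, and carries a fraction at most $C(r/\ell_j)^2$ of the mass of each. Since $r\leq1/\lambda_{j-1}$, we get
$$\mathfrak m(B_r)\leq C(r/\ell_j)^D\ell_j^D\Lambda_{j-1}^C\leq r^{D-o(1)}.$$
The mass distribution principle \cite[Chap.~4]{Fal} gives $\dim\mathcal K\geq D$.

Finally, let $D=2$. Generation $j+1$ then covers a fraction at least $c\delta_j\geq\Lambda_j^{-2}$ of generation $j$. By \eqref{eq:sep}, its area is at least $\Lambda_j^{-2C_1-4}\geq1/\lambda_j$. In any stage but the first, the first generation therefore has area at least $1/M$. The union $\mathcal G$ of the last cores of that stage thus satisfies
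$$|\mathcal G|\geq M^{-C}/A,$$
with $C$ absolute. Let $\mathcal G_t$ be the set of labels in $\mathcal G$ with $|\omega(t,X(t,a))|\geq A/2$. By \eqref{eq:big}, $\int_0^1|\mathcal G_t|\,dt\geq|\mathcal G|/M$. Since $X(t)$ preserves area,
$$\int_0^1\|\omega\|_{L^p}\,dt\geq\frac A2\,|\mathcal G|^{\frac1p}\int_0^1\frac{|\mathcal G_t|}{|\mathcal G|}\,dt\geq M^{10k(1-\frac1p)-C}.$$
For $p>1$ the right-hand side tends to infinity along the stages. This proves (iii), and Theorem \ref{th:main}. \qed

\section{Density of the data with finite lifespan}\label{s:dense}

The last three steps apply to any flow that satisfies (S), with either value of $\iota$. The iteration can therefore be restarted in the presence of another solution. This shows that no global smooth solution in the plane has a neighborhood made of global solutions.

\begin{theorem}\label{th:dense}
Let $(\theta_0,u_0)\in H^\infty$, with $\dv u_0=0$, generate a global smooth solution of $(B_{0,0})$. Let $k\geq3$, $\e>0$ and $D\in[0,2]$. There are data in $H^\infty$, within $\e$ of $(\theta_0,u_0)$ in $H^k$, whose solution blows up in finite time on a set of dimension $D$, with properties {\rm(i)--(iii)} at the blow-up time. In particular, the data with finite lifespan are dense in $H^\infty$.
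\end{theorem}

\begin{proof}
We place a weak singular solution far away, and restart its cascade shortly before it blows up. We use the classical stability given by the $H^k$ energy method \cite{CN,MB}. Suppose that a pair is bounded in $\cC([0,T];H^{k+1})$ and solves $(B_{0,0})$ up to an error that is small in $L^1(0,T;H^k)$. Then any smooth data that are $H^k$-close to it at one end of $[0,T]$ generate a smooth solution on $[0,T]$, which stays $H^k$-close. The smallness required depends only on $T$ and on the $H^{k+1}$ bound.

Let $\mathcal U^0=(\theta,u)$ be the given solution, and $\Pi^0$ its pressure. Take the solution of Theorem \ref{th:main} with $D=0$. Let $X^{(n)}$ be the flow at the beginning of its $n$-th stage, with parameters $k_n,L_n,M_n$. The system is invariant under
$$(\theta,u)\mapsto\bigl(\mu^2\theta(\mu t),\mu u(\mu t)\bigr).$$
We choose $\mu$ so small that the rescaled singular solution $\mathcal U^*$ has data of $H^k$ norm less than $\e/2$. It blows up at $T=1/\mu$. We then fix $\tau\in\,]0,T[$ such that
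$$\tau^2\bigl(\mu^2+\|\nabla^2\Pi^0\|_{L^\infty([0,T]\times\R^2)}\bigr)\leq1/4.$$

Rescale $[T-\tau,T]$ to $[0,1]$, and label the particles by their positions at time $T-\tau$. Then $\mathcal U^0$ and the slowed-down flow $X^{(n)}$ give flows $Y^0$ and $Y^n$ with $\iota=0$. Let $\Theta^0$ and $\Theta^n$ be their temperatures. The suprema of their pressure Hessians, in the sense of upper bounds, add up to at most $1/4$.

Relabelling does not change the quantities in \eqref{eq:quiet}, and the change of time multiplies $G$ by $(\mu\tau)^2$. So one path of $Y^n$ is $2cL_n$-quiet, with $c>0$ independent of $n$. The relabelling maps are bounded in every Sobolev norm, because the $X^{(n)}$ converge before time $1$. Thus \eqref{eq:gain} gives $|Y^n|_{S_k}\leq C\exp(L_n^{1/4})$ for large $n$.

Let $\mathcal T_R$ denote translation by $(R,0)$, and set
$$\widetilde Y=Y^0+\mathcal T_R(Y^n-a),\qquad\Theta=\Theta^0+\mathcal T_R\Theta^n.$$
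Fix $n$ and let $R\to\infty$. The residual $\cN(\widetilde Y)$ consists of cross terms, which tend to $0$ in $\cY^3$. The matrix $\sH$ of $\widetilde Y$ is $\leq1/4+o(1)$. Proposition \ref{p:inverse}(b) and interpolation give a flow $Y$ with $\|Y-\widetilde Y\|_s\to0$ for every $s$.

Choose $R=R_n\geq n$ so large that $\|Y-\widetilde Y\|_{S_k+k}\leq1/n$, that $\sH\leq1/2$ for $Y$, and that one path of $Y$ is $cL_n$-quiet. For large $n$, and after a translation of labels, $Y$ satisfies (S) with the given $k$, $L=cL_n$ and $M=e^{\sqrt L}$.

Steps four to six now give a solution on $[T-\tau,T[$ with the required behavior at time $T$. By \eqref{eq:small}, its value at time $T-\tau$ differs from that of $\mathcal U^0+\mathcal T_{R_n}\mathcal U^*$ by $o(1)$ in $H^k$, as $n\to\infty$.

On $[0,T-\tau]$, this sum is bounded in $H^{k+1}$ uniformly in $n$. It solves $(B_{0,0})$ up to cross terms that tend to $0$ in $L^1(H^k)$. By stability, our solution extends backward to $t=0$, and its data are within $\e/2+o(1)$ of $(\theta_0,u_0)$ in $H^k$.
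\end{proof}

\section{Further results and concluding remarks}

\subsection{Vanishing diffusivity}
None of the bounds on the vorticity in \cite{DP} is uniform in $\kappa$, even for a fixed smooth fluid initially at rest.

\begin{theorem}\label{th:kappa}
Let $\theta_0$ be given by Theorem \ref{th:main} with $D=2$. Let $(\theta^\kappa,u^\kappa)$ be the global solution of $(B_{\kappa,0})$ with data $(\theta_0,0)$. Then, for all $p\in\,]1,\infty]$,
$$\lim_{\kappa\to0}\int_0^1\|\omega^\kappa\|_{L^p}\,dt=\lim_{\kappa\to0}\int_0^1\|\pa_1\theta^\kappa\|_{L^p}\,dt=\infty.$$
\end{theorem}

\begin{proof}
On $[0,T]$ with $T<1$, the solution of Theorem \ref{th:main} solves $(B_{\kappa,0})$ up to the error $\kappa\Delta\theta$. The diffusion has the good sign in the $H^3$ energy estimate for the difference. So $(\theta^\kappa,u^\kappa)\to(\theta,u)$ in $\cC([0,T];H^3)$. The first limit follows from (iii) and Fatou's lemma. The second follows from the first and \eqref{eq:vort}.
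\end{proof}

\subsection{What remains open}
Our singular sets have zero area, because each generation covers only a fraction $O(\delta_j)$ of the previous one. This is the price of the upper bound on the pressure Hessian. We do not know whether the singular set can have positive area.

The proof of Theorem \ref{th:dense} uses the room available at infinity, and says nothing about density on the torus or in a bounded domain. Finally, our solutions are tuned at every stage by \eqref{eq:rest}, and we make no claim of stability.

\section*{Appendix}

\noindent\emph{Proof of Proposition \ref{p:inverse}.}
The Piola identity and the formula $\{f,g\}=\curl(f\nabla g)$ give
$$\cL\xi=\Bigl(\dv(JF^{-1}\xi),\ -\curl\bigl(F^T(\ddot\xi+\sH^T\xi)\bigr)\Bigr).$$
Let $\mathbb P$ be the Leray projector and $L^2_\sigma$ its range. Given $(f_1,f_2)\in\cY^0$, we look for
$$\xi=J^{-1}F(\nabla\Delta^{-1}f_1+\eta),\qquad\eta\in\cC^2([0,1];L^2_\sigma),\qquad\pa_t^\iota\eta(0)=\eta(1)=0.$$
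The first equation is then satisfied. The second follows from
$$\mathcal A\eta:=\mathbb P\bigl[F^T(\pa_t^2+\sH^T)(J^{-1}F\eta)\bigr]=\phi,$$
where
$$\phi=-\nabla^\perp\Delta^{-1}f_2-\mathbb P\bigl[F^T(\pa_t^2+\sH^T)(J^{-1}F\nabla\Delta^{-1}f_1)\bigr]\in\cC([0,1];L^2_\sigma).$$

We use the weak formulation on the space of $\eta\in H^1(0,1;L^2_\sigma)$ that vanish at $t=1$, and also at $t=0$ if $\iota=0$. With $z=J^{-1}F\eta$, the quadratic form of $-\mathcal A$ is
$$\iint\bigl(J|\dot z|^2+\dot J\,z\cdot\dot z-J\,z\cdot\sH z\bigr)\,da\,dt.$$
Since $z(1)=0$, we have $\iint|z|^2\leq\frac12\iint|\dot z|^2$. So this form is at least $\frac14\iint|\dot z|^2$. The Lax--Milgram lemma gives a unique weak solution, bounded by $[X]_0^C\|\phi\|_{\cC(L^2)}$.

The coefficient of $\ddot\eta$ in $\mathcal A$ is $\mathbb PJ^{-1}F^TF$. It is positive on $L^2_\sigma$, with inverse bounded by $[X]_0^C$. The equation therefore gives first $\eta\in H^2(0,1;L^2_\sigma)$, and then $\eta\in\cC^2([0,1];L^2_\sigma)$, with bounds of the same type. If $\iota=1$, the natural boundary condition is $\dot\eta(0)=0$, because $\dot F(0)=0$. Thus $\mathcal A$ is an isomorphism, and this defines $\cR:\cY^0\to\cX^0$.

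For higher regularity we use translations, as in \cite{EM}. Let $T_\zeta$ be the translation by $\zeta\in\R^2$. The operator $\cR^\zeta=T_\zeta\cR T_{-\zeta}$ is given by the same formulae with translated coefficients. Hence $\zeta\mapsto\cR^\zeta$ is smooth in operator norm, and its derivatives of order $j$ are bounded by $[X]_j^{C_j}$. Applying Leibniz's rule to $T_\zeta(\cR f)=\cR^\zeta T_\zeta f$ proves (a). The same argument bounds the derivatives of order $j$ of $\cR^\zeta$ by $[X]_{j+3}^{C_j}$, as operators from $\cY^3$ to $\cX^3$.

To prove (b), we set $Y=X+\xi$ and solve
$$\xi=-\cR\bigl(\cN(X)+\cQ(\xi,\xi)\bigr).$$
If $C_0$ is large, the right-hand side is a $\frac12$-contraction on the ball of $\cX^3$ of radius $2\|\cR\|\,\|\cN(X)\|_{\cY^3}$. This gives $Y$ and the first estimate.

The translate $T_\zeta\xi$ solves the same equation with $\cR^\zeta$ and $T_\zeta\cN(X)$. By the implicit function theorem, $\zeta\mapsto T_\zeta\xi$ is smooth with values in $\cX^3$. Differentiating the equation $s-3$ times in $\zeta$, we bound each derivative by a polynomial in the previous ones, in $[X]_s$ and in $\|\cN(X)\|_{\cY^s}$. This gives the second estimate. \qed

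\medbreak\noindent\emph{Proof of Lemma \ref{l:ode}.}
The weight $w$ varies by a factor at most $2$ on any interval of length $1/(2\Lambda)$. Subtracting a cut-off of $y_1$ supported in $[1-1/(2\Lambda),1]$, we may assume that $y_1=0$.

Set $z=y/w$. Multiplying the equation by $-y/w^2$ and integrating gives
$$\int_0^1\bigl(\dot z^2+(V-\varkappa^2\mathbf 1_I)z^2\bigr)\,dt=-\int_0^1\frac fw\,z\,dt.$$
Since $V-\varkappa^2\mathbf 1_I\geq-1$ and $z(1)=0$, the left-hand side is at least $\frac12\int\dot z^2$. This yields uniqueness, hence existence, and $|y|\leq2w\|f/w\|_{L^\infty}$. The equation then bounds $\ddot y$. Interpolation on intervals of length $1/(2\Lambda)$ bounds $\dot y$.

Let now $f=0$ and $y_1\neq0$. Then $\rho=\dot y/y$ starts from $0$ or $+\infty$ at $t=0$, and satisfies $\dot\rho\geq-1-\rho^2$. Hence $\rho\geq-\tan t>-2$ on $]0,1]$, which also prevents $y$ from vanishing there. \qed

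\begin{thebibliography}{99}
\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, preprint (2026).
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.
\bibitem{Br} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, \emph{J. Amer. Math. Soc.} 2 (1989), 225--255.
\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 35 (1982), 771--831.
\bibitem{Chae} D. Chae, Global regularity for the 2D Boussinesq equations with partial viscosity terms, \emph{Adv. Math.} 203 (2006), 497--513.
\bibitem{CN} D. Chae and H.-S. Nam, Local existence and blow-up criterion for the Boussinesq equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997), 935--946.
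\bibitem{CH} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis, arXiv:2210.07191.
\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force, arXiv:2505.20988.
\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
\bibitem{CC} A. D. D. Craik and W. O. Criminale, Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations, \emph{Proc. Roy. Soc. London A} 406 (1986), 13--26.
\bibitem{DP} R. Danchin and M. Paicu, Global well-posedness issues for the inviscid Boussinesq system with Yudovich's type data, \emph{Comm. Math. Phys.} 290 (2009), 1--14.
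\bibitem{EM} D. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, \emph{Ann. of Math.} 92 (1970), 102--163.
\bibitem{EP} T. M. Elgindi and F. Pasqualotto, From instability to singularity formation in incompressible fluids, arXiv:2310.19780.
\bibitem{Fal} K. Falconer, \emph{Fractal Geometry}, Wiley, 1990.
\bibitem{HL} T. Y. Hou and C. Li, Global well-posedness of the viscous Boussinesq equations, \emph{Discrete Contin. Dyn. Syst.} 12 (2005), 1--12.
\bibitem{MB} A. Majda and A. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.
\bibitem{Man} B. Mandelbrot, \emph{The Fractal Geometry of Nature}, Freeman, 1982.
\bibitem{Moffatt} H. K. Moffatt, Some remarks on topological fluid mechanics, in \emph{An Introduction to the Geometry and Topology of Fluid Flows}, Kluwer, 2001, 3--10.
\bibitem{OA} OpenAI, Finite time blowup for the Euler equation, preprint (2026).
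\bibitem{Z1} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.
\bibitem{Z2} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.
\bibitem{Ax} \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.
\bibitem{X} \emph{On finite-time blow-up of the 2D inviscid Boussinesq equations}, preprint, as quoted in \cite{Ax}.
\end{thebibliography}
\end{document}
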